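\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\calW}{\mathcal W}
\newcommand{\calF}{\mathcal F}
\newcommand{\calP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Frag}{Frag}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\diam}{diam}

\title[Distortion in dimension four]
{Distortion elements in homeomorphism groups of four-manifolds}
\author{Claude}
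\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a closed connected smooth four-manifold, with any fundamental
group. We prove that an element of $\Homeo_0(M)$ is distorted if and only
if its powers have sublinear displacement in the universal cover. For the
sphere this is a theorem of Calegari and Freedman. On the way we show that
the stable fragmentation norm and the stable displacement agree up to a
constant factor. When $\chi(M)\ne0$ or $M$ is the torus, the distorted
elements are exactly the non-spreading ones, which is the statement
conjectured by Militon for surfaces.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{CF}, Calegari and Freedman began the study of distortion in groups
of homeomorphisms. An element $f$ of a group is \emph{distorted} if it lies
in a subgroup with a finite generating set $S$ such that $|f^n|_S/n\to0$.
In \cite[Theorem C]{CF}, they proved that every homeomorphism of a sphere
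is distorted. In \cite[Section 6.2]{CF}, they found undistorted elements in
the identity component $\Homeo_0(M)$ for other closed manifolds $M$, by
following points in the universal cover $\tM$.

Their obstruction can be put as follows. Fix a Riemannian metric on $M$.
For $f\in\Homeo_0(M)$, let $\delta(f)$ be the infimum of
$\max_x d(\tilde fx,x)$ over the lifts $\tilde f$ obtained by lifting an
isotopy from the identity to $f$. The function $\delta$ is symmetric and
subadditive. So the \emph{drift}
\[
 \dr(f)=\lim_{n\to\infty}\delta(f^n)/n
\]
exists, and it vanishes when $f$ is distorted.

\begin{question}[The distortion problem, after Calegari, Freedman and Militon]
Which elements of $\Homeo_0(M)$ are distorted? Is positive drift the only
obstruction?
\end{question}

In \cite{Mi}, Militon studied this problem for compact orientable surfaces.
Let $d_n$ be the diameter of the image of a compact fundamental domain
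under a lift of $f^n$, and call $f$ \emph{non-spreading} if $d_n/n\to0$. He
proved that $f$ is distorted if $d_n\log d_n/n\to0$, and conjectured that
non-spreading suffices; see also the problem list \cite{NY}. His main tool
is the fragmentation norm $\Frag(f)$. This is the least number of factors
needed to write $f$ as a product of homeomorphisms, each supported in a
member of a fixed finite cover by balls. On any compact manifold, he showed
that $f$ is distorted if $\Frag(f^n)\log\Frag(f^n)=o(n)$. His upper bounds
for $\Frag$ use the topology of surfaces.

In \cite{MR}, Mann and Rosendal proved that $\Frag$ gives the canonical
quasi-isometry type of $\Homeo_0(M)$, and bounded it from below by using
$\tM$. A recent account is \cite[Section 8]{Ro}. As far as we know, $S^4$
is the only closed four-manifold for which an answer to the question has
been published.

Our main result answers it for all smooth ones.

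\begin{theorem}\label{intro:main}
Let $M$ be a closed connected smooth four-manifold. An element
$f\in\Homeo_0(M)$ is distorted in $\Homeo_0(M)$ if and only if $\dr(f)=0$.
\end{theorem}

There is no hypothesis on $\pi_1(M)$ and no logarithmic loss, and $f$ need
not be a limit of diffeomorphisms. Most of the work goes into the following
estimate.

\begin{theorem}\label{intro:stable}
For $M$ as above there is a constant $C$ such that every $f\in\Homeo_0(M)$
satisfies
\[
 C^{-1}\dr(f)\leq\lim_{n\to\infty}\frac{\Frag(f^n)}n\leq C\dr(f).
\]
\end{theorem}

For example, suppose that $\pi_1(M)=\langle a,t\mid tat^{-1}=a^3\rangle$,
and let $f$ turn a circle representing $a$ once around, with support in a
tubular neighborhood. Then $\delta(f^n)$ is unbounded, but it is
$O(\log n)$. So $f$ is distorted.

The idea behind the proof comes from continuous combinatorics. In
\cite[Sections 4 and 5]{Wa}, Wang constructs graph homomorphisms from maps
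which are slow in one coordinate. He replaces long paths by short words,
and passes from one short word to the next by carrying across one relation
cell at a time. The tracks of the resulting contraction are short, and its
Lipschitz constant in the transverse direction may be arbitrarily large.
This suits the group $\Homeo_0(M)$, where only the tracks of an isotopy
have a cost. In Section~\ref{sec:thin} we cut a homeomorphism into a
bounded number of factors which are long in one direction only. In
Sections~\ref{sec:carry} and~\ref{sec:insertion} we shrink such factors
along contractions of Wang's type.

The factors may have linear displacement even when $f$ has no drift.
General position removes this excess along a skeleton of codimension three
(Section~\ref{sec:reduction}), and leaves a homeomorphism supported near a
two-complex. The difficulty special to dimension four arises at this point.
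A two-complex cannot in general be moved off itself, so the displacement
arguments of \cite{BIP,Ts} do not apply, and its codimension is too small
to repeat the previous step. However, it can be moved off a graph. In
Section~\ref{sec:removal} we use this to eliminate the factors one at a
time, passing to a longer product each time.

We also use the commutator constructions of Anderson \cite{An}, Fisher
\cite{Fi}, and Burago, Ivanov and Polterovich \cite{BIP}, and we say where
they occur. Non-smoothable four-manifolds are not treated. The last section
compares drift with spreading, and justifies the example above. This paper
was written by an AI system.

\section{Preliminaries}

Throughout, $M$ is a closed connected smooth four-manifold. The letter $C$
denotes constants depending only on $M$ and on the data fixed in this
section. The symbol $\Phi(\lambda)$ denotes finite constants which may also
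depend on $\lambda$. Both may change from line to line.

\subsection{Lifts and fragmentation}
An isotopy of $M$ starts at the identity, and we identify it with its lift
to $\tM$ starting at the identity. Let $G$ be the group of final maps of
these lifts. Its elements commute with the deck transformations, so they
are uniformly continuous. For $g\in G$ put
\[
 \delta(g)=\max_{x\in\tM}d(gx,x).
\]
The metric $\delta(gh^{-1})$ makes $G$ a topological group. The projection
$G\to\Homeo_0(M)$ is a surjective local homeomorphism, since $\Homeo(M)$ is
locally contractible \cite{EK}. In particular, closed subgroups of $G$ are
Baire spaces. The \emph{excursion} of an isotopy $(g_t)$ is
$\max_t\delta(g_t)$.

Elements of $G$ act on $M$ through the projection. We say that $g$ is
supported in $K\subseteq M$ if it fixes every point over $M\setminus K$.
For an open set $O\subseteq M$, let $G(O)$ be the group of final maps of
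isotopies supported in compact subsets of $O$. A \emph{chart} is a
topological embedding $\psi:\R\times\R^3\to M$, which need not be smooth.
A \emph{ball} is the interior of a smoothly embedded closed four-disk. By
the Alexander trick, every compactly supported homeomorphism of a ball $B$
defines an element of $G(B)$.

We need two known results.

\begin{lemma}[Edwards and Kirby]\label{lem:EK}
If balls $B_1,\ldots,B_q$ cover $M$, then every $g\in G$ sufficiently close
to the identity is a product $g_1\cdots g_q$ with $g_i\in G(B_i)$. For
every open set $O$, the group $G(O)$ is generated by the groups $G(B)$ with
$B\subseteq O$ a ball.
\end{lemma}

See \cite[Corollary 1.3]{EK} and its proof. The factors there are close to
the identity, so the equality holds for the lifts as well.

\begin{lemma}[Fisher's construction]\label{lem:Fisher}
Let $h_1,h_2,\ldots$ be homeomorphisms of $M$ supported in one ball. There
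is a set of three elements of $\Homeo_0(M)$ in which $h_j$ is a word of
length at most $4j+4$, for every $j$.
\end{lemma}

See \cite[Construction 2.3]{LM}; the construction goes back to \cite{Fi}
and is used in \cite{CF}.

\subsection{Skeleta and fixed data}\label{subsec:data}
Fix a smooth triangulation of $M$. Let $\Lambda$ be its one-skeleton. Let
$Q$ be the dual two-complex, spanned in the barycentric subdivision by the
barycenters of the simplices of dimension at least two. Each top simplex of
the subdivision is the join of a face in $\Lambda$ and a face in $Q$. This
gives a compact polyhedron $\Sigma$ and a surjection
$\Sigma\times[0,1]\to M$. It sends $\Sigma\times\{0\}$ onto $\Lambda$ and
$\Sigma\times\{1\}$ onto $Q$, and identifies $\Sigma\times(0,1)$ with
$M\setminus(\Lambda\cup Q)$. Let $N$ be the image of $\Sigma\times(1/2,1]$.
It is an open neighborhood of $Q$ whose closure misses $\Lambda$.

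Choose a smooth vector field $\Xi$ which is nowhere tangent to an edge of
$\Lambda$, and which at each vertex lies outside the span of any two edge
directions. After scaling $\Xi$ down, its flow $\phi^t$ has the property
that
\begin{equation}\label{eq:band}
 (x,t)\longmapsto\phi^t(x)\quad\text{is injective on }\Lambda\times[-2,2].
\end{equation}
Write $\phi=\phi^1$. Fix a cover of $M$ by balls $B_1,\ldots,B_q$, each of
which misses $\Lambda$ or misses $\phi(\Lambda)$.

Now rescale the metric, so that the injectivity radius exceeds $10$ and
Lemma~\ref{lem:EK} applies to this cover whenever $\delta(g)\leq1$. Call
such elements \emph{small}. Let $\|g\|$ be the word length of $g$ in the
small elements. Then $\delta(g)\leq\|g\|$. For $f\in\Homeo_0(M)$, let
$\|f\|$ be the minimum over its lifts in $G$. A fixed element of $G$
conjugates $G(B_i)$ into the small elements. Hence $\|f\|$ is comparable to
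the fragmentation norm for this cover, and so for any finite cover by balls
\cite[Section 2.3]{MR}.

An increasing homeomorphism of $[0,1]$ acts on $\Sigma\times[0,1]$, and
linear interpolation to the identity makes it an element of $G$. We call
these elements \emph{radial}. The same interpolation and uniform continuity
show that $\|\kappa\|\leq C$ for all radial $\kappa$.

Choose a finite graph $\Gamma$ in $M$ with smooth edges, whose vertices are
$1$-dense, and in which vertices at distance at most $3$ are joined by an
edge of length at most $4$. By general position we take $\Gamma$ disjoint
from $\Lambda\cup Q$. Choose $\eps>0$ such that
\[
 \Gamma\subset V:=\Sigma\times(\eps,1-\eps).
\]
Fix a vertex $o$ of $\Gamma$, and a metric ball $B_*\subseteq V$ about $o$
of radius at most $1/2$. Let $T$ be a radial element given by
$s\mapsto\eps s$ on $[0,1-\eps]$. The sets $T^i(V)$, $i\geq0$, are pairwise
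disjoint. The maps $T^i$ are equicontinuous over $\overline V$, so
\begin{equation}\label{eq:equi}
 \sup_{i\geq0}\delta(T^igT^{-i})\longrightarrow0
 \quad\text{as }\delta(g)\to0,\ g\in G(V).
\end{equation}

\subsection{Slides and expressions}
An isotopy $(k_t)_{0\leq t\leq1}$ has \emph{speed} at most $D$ if its
tracks $t\mapsto k_t(x)$ are $D$-Lipschitz. We use the same word for
homotopies. A \emph{slide of length $D$} is the final map of an isotopy of
speed at most $D$ which is compactly supported in $V$. The inverse of a
slide is a slide of the same length.

An \emph{expression} is built from small elements by two operations. We may
multiply two expressions. We may also conjugate an expression by a slide,
provided that its value is supported in $V$. Let $\calW(A,D)$ be the set of
values of expressions using at most $A$ small elements and slides in all,
with total slide length at most $D$. Both parameters add under products,
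and
\begin{equation}\label{eq:W}
 \|g\|\leq2(A+D)\qquad\bigl(g\in\calW(A,D)\bigr).
\end{equation}
Theorem~\ref{intro:stable} only needs the norm. The parameter $A$ is kept
separately in order to avoid a logarithm in Theorem~\ref{intro:main}.

\subsection{Arcs in dimension four}
Let $I$ be a finite disjoint union of compact intervals.

\begin{lemma}\label{lem:arcs}
Let $O$ be a Riemannian four-manifold without boundary.
\begin{enumerate}
\item Every smooth homotopy $e_t:I\to O$ can be $C^1$-approximated by a
smooth family of embeddings. If $e_0$ is an embedding, it can be kept
fixed.
\item If $(e_t)$ is a smooth family of embeddings of speed less than $D$,
there is a compactly supported isotopy $(k_t)$ of $O$, of speed less than
$D$, with $k_te_0=e_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
A double point imposes four conditions on three parameters, and a zero of
the derivative imposes four conditions on two. So (1) follows from
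transversality. For (2), extend $\partial_te_t$ to a time-dependent vector
field, and cut it off inside the open set where its length is less than
$D$.
\end{proof}

A closed set $X$ of dimension at most two has empty interior in $\R^4$ and
separates no connected open set \cite[Theorem IV 4 and its
corollaries]{HW}. Consequently every map $I\to\R^4$ is a uniform limit of
maps into $\R^4\setminus X$.

\section{Shears and thin factorizations}\label{sec:thin}

We first write each element of $G$ as a product of eight factors whose
supports behave like graphs. The number eight does not depend on the
element, and the supports can be made as fine as we wish.

A \emph{shear} is an element which, in some chart, has the form
\[
 (s,y)\longmapsto\bigl(\xi^{a(y)}(s),y\bigr).
\]
Here $\xi$ is a compactly supported flow on $\R$, and $a:\R^3\to\R$ is
continuous and compactly supported. Its isotopy is obtained by scaling $a$.
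Inverses and conjugates of shears are shears.

A \emph{tube system} of size $L$ and mesh $\theta$ in a chart $\psi$ is a
set $\psi([-L,L]\times\bigcup_iD_i)$, where the $D_i\subseteq[-L,L]^3$ are
finitely many disjoint closed boxes of diameter at most $\theta$. Its
\emph{axes} are the segments over the centers of the boxes, regarded as one
embedding $e:I\to\R^4$.

For small $\rho$, take a partition of unity subordinate to the interiors of
the boxes $\rho(z+[-3/4,3/4]^3)$, $z\in\Z^3$, and group its terms by the
class of $z$ modulo two. Multiplying by $a$ splits $a$ into eight summands.
Thus every shear is a product of eight shears, each supported in the
interior of a tube system. The size is fixed and the mesh is arbitrarily
small.

\begin{lemma}[Moving tubes]\label{lem:tubes}
Given a chart $\psi$ and $L,\eta>0$, there is $\theta>0$ with the following
property. Let $Z$ be a tube system of size $L$ and mesh $\theta$. Let
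$O\subseteq M$ be open, and suppose that some map $I\to\psi^{-1}(O)$ is
within $\theta$ of the axes. Then $c(Z)\subseteq O$ for some
$c\in G(\psi(\R^4))$ with $\delta(c)\leq\eta$.
\end{lemma}

\begin{proof}
Work in $\R^4$. Smooth the given map, and apply Lemma~\ref{lem:arcs} to the
linear homotopy from the axes to it. This gives an isotopy of speed at most
$3\theta$ whose final map $c_1$ takes the axes into $\psi^{-1}(O)$. Inside
slightly larger disjoint tubes, squeeze each cross-section toward its
center. This gives $c_2$, which moves points by at most $2\theta$ and takes
the tubes into $c_1^{-1}\psi^{-1}(O)$. For small $\theta$, both isotopies
can be supported in $[-L-1,L+1]^4$. A lift of $\psi$ to $\tM$ is uniformly
continuous on this cube, so $c=\psi c_1c_2\psi^{-1}$ works.
\end{proof}

Call a compact set $K\subseteq M$ \emph{$\eta$-thin} if there are an open
set $U\supseteq K$ and a number $\eta'<\eta$ with the following property:
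for every compact $X\subseteq M$ of dimension at most two, some $c\in G$
satisfies $\delta(c)\leq\eta'$ and $c(X)\cap U=\emptyset$. By
Lemma~\ref{lem:tubes} with $O=M\setminus X$, the eight factors of a shear
have $\eta$-thin supports once the mesh is small enough.

An element is \emph{$(\eta,E)$-thin in $O$} if it is the final map of an
isotopy of excursion at most $E$, supported in an $\eta$-thin subset of
$O$. We omit $O$ when $O=M$.

\begin{lemma}\label{lem:union}
Let $K$ be $\eta$-thin, possibly empty, and let $h\in G$. There is
$\theta>0$ such that $K\cup h(K')$ is $\eta$-thin for every $\theta$-thin
set $K'$.
\end{lemma}

\begin{proof}
Let $U,\eta'$ witness that $K$ is $\eta$-thin. Choose $0<\rho<\eta-\eta'$
such that $U$ contains the $3\rho$-neighborhood of $K$. Choose $\theta$
such that $\delta(c')\leq\theta$ implies $\delta(hc'h^{-1})\leq\rho$. Let
$U'$ witness that $K'$ is $\theta$-thin. Given $X$, first move it off $U$
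by $c$, and then move $h^{-1}c(X)$ off $U'$ by $c'$. The element
$hc'h^{-1}c$ has displacement at most $\eta'+\rho$. It moves $X$ off both
$h(U')$ and the $\rho$-neighborhood of $K$.
\end{proof}

The next lemma regroups a long product. Let $g_1,\ldots,g_r\in G$. For
$1\leq j\leq r$ and $1\leq b\leq m$, let $e_{j,b}$ be the final map of an
isotopy supported in a compact set $K_{j,b}$. We call
$e_{j,1},\ldots,e_{j,m}$ the $j$th row. Put
\[
 g_{j,b}=e_{j,b+1}\cdots e_{j,m}\,g_j,\qquad
 P_{j,b}=g_{1,b}\cdots g_{j,b}\qquad(0\leq b\leq m),
\]
and $U_b=P_{r,b-1}P_{r,b}^{-1}$ for $1\leq b\leq m$.

\begin{lemma}[Sorting]\label{lem:sort}
With this notation,
\begin{equation}\label{eq:sort}
 P_{r,0}=U_1\cdots U_m\,g_1\cdots g_r,\qquad
 U_b=\prod_{j=1}^rP_{j-1,b}\,e_{j,b}\,P_{j-1,b}^{-1}.
\end{equation}
Given $\eta>0$, there are numbers $\theta_j>0$, where $\theta_j$ depends
only on $\eta$, the $g_i$ and the earlier rows with their supports, such
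that the following hold whenever each $K_{j,b}$ is $\theta_j$-thin.
\begin{enumerate}
\item The set $\bigcup_{i\leq j}P_{i-1,b}(K_{i,b})$ is $\eta$-thin for all
$j$ and $b$.
\item If all $g_j$ are trivial, and all the isotopies have excursion at
most $E$ and support in $O$, then each $U_b$ is $(\eta,2mrE)$-thin in $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first identity telescopes. The second follows by induction from
\[
 P_{j,b-1}P_{j,b}^{-1}=P_{j-1,b-1}\,e_{j,b}\,P_{j-1,b}^{-1}.
\]
Since $P_{j-1,b}$ involves only the earlier rows, Lemma~\ref{lem:union}
supplies $\theta_j$ and proves (1). For (2), run the isotopies of the
factors of $U_b$ one after another. Each intermediate map is the right side
of the last display, with $e_{j,b}$ replaced by a stage of its isotopy. Its
displacement is at most $2mrE$.
\end{proof}

\begin{proposition}[Thin factorization]\label{prop:thin}
\leavevmode
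\begin{enumerate}
\item Every $c\in G$ is a product of at most $C\|c\|$ shears, each having a
chart whose image is one of the $B_i$. For every $\eta>0$, it is a product
of eight $(\eta,C\|c\|)$-thin elements.
\item For every $v\in G(O)$ there is $E$ such that, for every $\eta>0$, the
element $v$ is a product of eight elements which are $(\eta,E)$-thin in
$O$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be a ball and $g\in G(B)$. Choose a chart onto $B$ in which $g$ is
supported in $(1/2,1)^4$. There is a product $S$ of four shears, one for
each coordinate, which equals $x\mapsto x/2$ on $[-1,1]^4$. Following
Anderson \cite{An}, put $h=\prod_{i\geq0}S^igS^{-i}\in G(B)$. Then
$g=(hSh^{-1})S^{-1}$ is a product of eight shears with charts onto $B$.

By Lemma~\ref{lem:EK}, $c$ is therefore a product of at most $8q\|c\|$
shears in the $B_i$, and $v$ is a product of shears in balls contained in
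$O$. Split each shear into eight factors, and take these as the rows in
Lemma~\ref{lem:sort}, choosing the meshes in order. The excursion of each
factor is at most the diameter of a lift of its ball, whatever the mesh.
Lemma~\ref{lem:sort}(2) gives both conclusions.
\end{proof}

\section{Contractions with one carry on each track}\label{sec:carry}

A shear is cheap if the axes of its tubes can be contracted along short
tracks. We will only be given coarse tracks, and filling the gaps between
them can be expensive. So we arrange that each track crosses just one
filling. This is the carrying argument of \cite[Lemma 4.1]{Wa}, with the
Baumslag--Solitar relation replaced by arbitrary relations of bounded
length. A similar sweep bounds the filling length of a combable group; see
\cite{Ri}.

Let $\mu\geq1$ and let $R\geq1$ be an integer. A \emph{$(\mu,R)$-ladder}
for a path $\beta:[0,1]\to\tM$ is an array of points $z_{p,j}\in\tM$, with
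$0\leq p\leq a$ and $0\leq j\leq R$, such that:
\begin{enumerate}
\item horizontally or vertically adjacent entries are at distance at most
$\mu$;
\item all $z_{p,0}$ equal one lift of $o$;
\item for some $0=t_0\leq\cdots\leq t_{a+1}=1$, we have
$d(\beta(t),z_{p,R})<1/2$ whenever $t_p\leq t\leq t_{p+1}$.
\end{enumerate}
There is no bound on $a$.

\begin{lemma}[One carry]\label{lem:carry}
A path with a $(\mu,R)$-ladder can be homotoped to a lift of $o$ in four
stages, of speeds at most $6$, $C\mu R$, $\Phi(\mu)$ and $C\mu R$. The
second and fourth stages take place over $\Gamma$.
\end{lemma}

\begin{proof}
Replace each entry by a nearest vertex over $\Gamma$. Join adjacent entries
by shortest edge paths, parametrized at constant speed. These paths have
length at most $C\mu$, and those in the top row have length at most $4$. Up
to deck transformations, the loops around the squares of the array belong
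to a finite set depending only on $\mu$. Each has a Lipschitz filling,
since $\tM$ is simply connected. We obtain a $\Phi(\mu)$-Lipschitz map
\[
 \Theta:[0,a]\times[0,R]\longrightarrow\tM.
\]
It is constant on the bottom side, and it runs over $\Gamma$ at speed at
most $C\mu$ along each integer grid line.

Perturb the $t_p$ so that they increase strictly. For $p<a$, as $t$ runs
through $[t_p,t_{p+1}]$, let the triple $(x,x',y)(t)$ follow the polygonal
path
\[
 (p,p,R)\to(p+1,p,R)\to(p+1,p,0)\to(p+1,p+1,0)\to(p+1,p+1,R).
\]
On $[t_a,1]$ keep it at $(a,a,R)$. We always have $|x-x'|\leq1$. Moreover
$x$ is an integer unless $y=R$, and $x'$ is an integer unless $y=0$.

The point $\Theta(x(t),R)$ is within $6$ of $\beta(t)$. The first stage
moves $\beta(t)$ to it along the short geodesic. The other three stages are
the images under $\Theta$ of the linear motions
\[
 (x,R)\to(x,y),\qquad (x,y)\to(x',y),\qquad (x',y)\to(x',0).
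\]
All of them are continuous in $t$. The two vertical motions stay on grid
lines, and the horizontal one has length at most one.
\end{proof}

\begin{lemma}\label{lem:shear}
Let $\sigma$ be a shear whose chart has image $B$. If every path in $\tM$
over $B$ has a $(\mu,R)$-ladder, then $\sigma\in\calW(\Phi(\mu),C\mu R)$.
\end{lemma}

\begin{proof}
After splitting $\sigma$ into eight factors, we may assume that it is
supported in a tube system $Z$ whose mesh $\theta$ is given by
Lemma~\ref{lem:tubes} for $\eta=1$. Apply Lemma~\ref{lem:carry} to a lift
of each axis, and project to $M$. This gives a homotopy of maps $I\to M$ in
four stages.

Make it stationary near the ends of the stages. Smooth it by embedding $M$
in a Euclidean space, mollifying, and projecting back. The speed bound of
each stage is multiplied by at most a constant. Now apply
Lemma~\ref{lem:arcs}, working inside $V$ during the second and fourth
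stages. If the approximations are close enough, we get an embedding
$e_0:I\to M$, within $\theta$ of the axes in the chart, and elements
$k_1,\ldots,k_4\in G$ with the following properties. The elements $k_2,k_4$
are slides of length $C\mu R$. The norms of $k_1,k_3$ are at most
$\Phi(\mu)$. With $k=k_4k_3k_2k_1$, the open set
\[
 O=k^{-1}(B_*)\cap(k_2k_1)^{-1}(V)
\]
contains $e_0(I)$.

Lemma~\ref{lem:tubes} gives a small $c$ with $c(Z)\subseteq O$. The element
$g=(kc)\sigma(kc)^{-1}$ is supported in $B_*$. So it is small, and it may
be conjugated by $k_4^{-1}$ in an expression. The element
\[
 k_3^{-1}(k_4^{-1}gk_4)k_3=(k_2k_1c)\,\sigma\,(k_2k_1c)^{-1}
\]
is supported in $V$, so it may be conjugated by $k_2^{-1}$. Writing $k_1$
and $k_3$ as products of small elements gives the required expression for
$\sigma$.
\end{proof}

\section{Insertion of letters into long words}\label{sec:insertion}

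Consider a long word whose letters have bounded displacement, but possibly
very large norm. We show that inserting letters of bounded norm changes its
value by an element whose norm is linear in the length of the word. We
start with the case where the change has thin support.

\begin{lemma}\label{lem:compare}
Let $\lambda\geq1$, and let $g_1,\ldots,g_r\in G$ satisfy
$\delta(g_j)\leq\lambda$. Put $P_j=g_1\cdots g_j$. Let $e_j$ be the final
map of an isotopy of excursion at most $\lambda$, supported in a compact
set $K_j$. If $K=\bigcup_jP_{j-1}(K_j)$ is $1$-thin, then
\[
 u:=(e_1g_1)\cdots(e_rg_r)\,P_r^{-1}\in\calW(\Phi(\lambda),Cr\lambda).
\]
In particular, a $(1,E)$-thin element has norm at most $\Phi(E)$.
\end{lemma}

\begin{proof}
A small element moves $K$ off $\Lambda\cup Q$, and a radial element then
moves it into $V$. Conjugating all the data and increasing $\lambda$ by a
constant, we may assume that $K\subset V$.

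\smallskip\noindent
\emph{Chains.}
We have $u=\prod_jP_{j-1}e_jP_{j-1}^{-1}$. Running the isotopies of the
$e_j$ one after another gives an isotopy to $u$ supported in $K$. Every
stage $h$ of it has the form $g'_1\cdots g'_rP_r^{-1}$, where
$g'_j=e'_jg_j$ and $e'_j$ is a stage of the isotopy of $e_j$. For
$x\in\tM$ define
\[
 x_j=P_j^{-1}x,\qquad x_{2r-j}=g'_{j+1}\cdots g'_r\,x_r
 \qquad(0\leq j\leq r).
\]
This is a chain from $x$ to $hx$, with steps of length at most $2\lambda$,
and it depends continuously on $x$. If $x$ is not over $K$, then $x_{j-1}$
is not over $K_j$, so $g'_jx_j=x_{j-1}$ for all $j$. In that case the chain
is a palindrome, that is, $x_{2r-j}=x_j$.

\smallskip\noindent
\emph{A commutator.}
We use the displacement trick of \cite{BIP}. Take closely spaced stages
$h_0=u,h_1,\ldots,h_n=1$ of the isotopy, and put
$H=\prod_{i=0}^{n-1}T^ih_iT^{-i}$. The sets $T^i(V)$ are disjoint, so
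\[
 HTH^{-1}T^{-1}=u\prod_{i=1}^nT^ih_ih_{i-1}^{-1}T^{-i}.
\]
By \eqref{eq:equi}, the last product is small if the spacing is fine
enough. By Proposition~\ref{prop:thin}(1), the element $HTH^{-1}$ is a
product of at most $C$ shears with charts onto sets $H(B_l)$. In view of
Lemma~\ref{lem:shear}, it remains to find a $(C\lambda,2r+1)$-ladder for
$H\circ\alpha$, for every path $\alpha$ over one of the balls $B_l$.

\smallskip\noindent
\emph{The ladder.}
The compact sets $T^i(K)$, $0\leq i<n$, are disjoint. So we can divide
$[0,1]$ into finitely many intervals, such that on each of them $\alpha$
passes over at most one of these sets, and at the interior division points
it lies over none. On each interval, $H\alpha=T^ih_iT^{-i}\alpha$ for one
index $i$. Apply $T^i$ to the chain of $h_i$ starting at $T^{-i}\alpha(t)$.
Since $\delta(T^i)\leq C$, this gives a continuous family of chains from
$\alpha(t)$ to $H\alpha(t)$ with steps at most $C\lambda$. Sample it
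finely, and use the samples as columns.

At an interior division point, the chains coming from the two sides are
palindromes based at the same point. A palindrome is joined to the constant
chain by the columns obtained on replacing $x_j$ and $x_{2r-j}$ by
$x_{\min(j,p)}$, for $p=r,r-1,\ldots,0$. Each replacement moves an entry by
at most one step of the chain. Insert these columns for both sides.
Finally, $\alpha$ stays within $C$ of one lift of $o$, which we add as the
bottom row. This is the required ladder.

The last assertion is the case $r=1$, $g_1=1$, together with \eqref{eq:W}.
\end{proof}

\begin{proposition}[Insertion]\label{prop:insert}
Let $\lambda\geq1$, and suppose that $\delta(g_j)\leq\lambda$ and
$\|c_j\|\leq\lambda$ for $1\leq j\leq r$. Then
\[
 (c_1g_1\cdots c_rg_r)(g_1\cdots g_r)^{-1}
 \in\calW(\Phi(\lambda),Cr\lambda).
\]
Hence the norms of $c_1g_1\cdots c_rg_r$ and $g_1\cdots g_r$ differ by at
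most $Cr\lambda+\Phi(\lambda)$.
\end{proposition}

\begin{proof}
For $j=1,\ldots,r$ in turn, use Proposition~\ref{prop:thin}(1) to write
$c_j=e_{j,1}\cdots e_{j,8}$ with $(\theta_j,C\lambda)$-thin factors. Here
$\theta_j$ is given by Lemma~\ref{lem:sort} for $\eta=1$. By
\eqref{eq:sort}, the element in question is $U_1\cdots U_8$. We have
$\delta(g_{j,b})\leq C\lambda$ and $g_{j,b-1}=e_{j,b}g_{j,b}$. So
Lemma~\ref{lem:compare} applies to each $U_b$, by
Lemma~\ref{lem:sort}(1).
\end{proof}

Taking all $g_j$ trivial and $\lambda=1$, we get
\begin{equation}\label{eq:structure}
 g\in\calW(C,C\|g\|)\qquad\text{for every }g\in G.
\end{equation}

\section{Reduction to the complement of a graph}\label{sec:reduction}

We next cut off an isotopy near the region swept out by $\Lambda$. A point
can be picked up by the moving graph, dropped, and picked up again, and in
this way it might travel much farther than any point does under the
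original isotopy. We show that, after a perturbation, no point takes more
than two such rides. The count is the one made for shadows in engulfing
\cite{St}. Our maps are not smooth, so we use Baire category in place of
transversality.

Let $\calP$ be the closure of $G(M\setminus\Lambda)$ in $G$. Its elements
fix $\Lambda$ pointwise. A \emph{brush} in an open set $O$ is a set
$\psi([-1,1]\times Y)$, where $\psi$ is a chart into $O$ and $Y$ is a
compact nowhere dense subset of a coordinate axis of $\R^3$. A brush lies
in tube systems of fixed size and arbitrarily small mesh. By
Lemma~\ref{lem:tubes}, elements of $G(O)$ arbitrarily close to the identity
move it off any given compact set $X$ of dimension at most two. Elements of
$\calP$ take brushes in $M\setminus\Lambda$ to brushes in
$M\setminus\Lambda$. Hence, for such a brush $Z$,
\begin{equation}\label{eq:generic}
 \{v\in\calP:v(Z)\cap X=\emptyset\}
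 \quad\text{is open and dense in }\calP.
\end{equation}
The same holds with $v^{-1}$ in place of $v$.

\begin{proposition}\label{prop:reduce}
Let $F\in G$ be the final map of an isotopy of excursion at most $E$, where
$E\geq1$. Then $F=c\,u\,c'v$, where $u,v\in G(M\setminus\Lambda)$ and
\[
 \|c\|,\|c'\|\leq2,\qquad \delta(u),\delta(v)\leq CE.
\]
\end{proposition}

\begin{proof}
Write $F$ as the product of the increments $F_{t_{i-1}}^{-1}F_{t_i}$ of the
isotopy, chosen to be small, and fragment each by Lemma~\ref{lem:EK}. By
the choice of the balls, an element of $G(B_l)$ has the form
$v\phi v'\phi^{-1}$ with $v,v'\in G(M\setminus\Lambda)$, one of which is
trivial. Thus $F=R_J$ for some $J$, where
\[
 R_j=v_1\phi^{\epsilon_1}\cdots v_j\phi^{\epsilon_j},\qquad
 v_j\in\calP,\quad\epsilon_j=\pm1,
\]
and
\begin{equation}\label{eq:prefix}
 \delta(R_{j-1}v_j\phi^t)\leq CE\qquad(|t|\leq1).
\end{equation}
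For $x\in\Lambda$, consider the arc
\[
 S_j(x)=\{R_{j-1}v_j\phi^{\epsilon_jt}(x):0\leq t\leq1\}\subset M.
\]
It runs from $R_{j-1}(x)$ to $R_j(x)$. Let $S_j^\circ(x)$ be this arc
without its initial point. For $Y\subseteq\Lambda$, write $S_j(Y)$ and
$S_j^\circ(Y)$ for the unions over $x\in Y$. For fixed $j$ the arcs are
disjoint, by \eqref{eq:band}. Put
\[
 X_j=\bigcup_{i<j}S_i(\Lambda),\qquad
 Y_j=\{x\in\Lambda:S_j^\circ(x)\cap X_j\ne\emptyset\}.
\]
Then $X_j$ is compact of dimension at most two, and $Y_j$ is
$\sigma$-compact.

\smallskip\noindent
\emph{General position.}
Fix a countable dense set $\Lambda_*\subset\Lambda$ containing the
vertices. We perturb $v_1,\ldots,v_J$ within $\calP$, in this order, so
that
\begin{equation}\label{eq:position}
 Y_j\cap\Lambda_*=\emptyset,\qquad
 S_j^\circ(\Lambda)\cap S_i(Y_{i'})=\emptyset\quad(i'\leq i<j).
\end{equation}
Suppose that the earlier choices have been made. The first condition asks
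that $v_j$ move countably many half-open flow segments off
$R_{j-1}^{-1}(X_j)$. These segments are countable unions of brushes in
$M\setminus\Lambda$. The second condition holds if $v_j^{-1}$ moves
$R_{j-1}^{-1}(S_i(Y_{i'}))\setminus\Lambda$ off the compact set
$\phi^{[-1,1]}(\Lambda)$. Since $Y_{i'}$ misses $\Lambda_*$, it is a
countable union of compact nowhere dense subsets of open edges. Using the
images of small flow boxes as charts, we see that the set to be moved is
again a countable union of brushes in $M\setminus\Lambda$. By
\eqref{eq:generic}, both conditions hold for a dense set of $v_j\in\calP$.

We make the perturbations so slight that \eqref{eq:prefix} persists, with a
larger constant, and $FR_J^{-1}$ is small.

\smallskip\noindent
\emph{The cutoff.}
For $\rho>0$, choose a smooth function $b_j:M\to[0,1]$ which equals one
near the band $\{\phi^{\epsilon_jt}(x):x\in\Lambda,\ 0\leq t\leq1\}$ and is
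supported within $\rho$ of it. Let $\phi_j$ be the time-one map of
$\epsilon_jb_j\Xi$. For times in $[0,1]$, the flow of this field agrees
with $\phi^{\epsilon_jt}$ near $\Lambda$. So
$\phi_j^{-1}\phi^{\epsilon_j}\in G(M\setminus\Lambda)$. Put
\[
 \gamma_j=(R_{j-1}v_j)\,\phi_j\,(R_{j-1}v_j)^{-1},\qquad
 u_\rho=\gamma_J\cdots\gamma_1.
\]
Then $R_j\in\gamma_jR_{j-1}\calP$, and hence $u_\rho^{-1}R_J\in\calP$.

\smallskip\noindent
\emph{Counting rides.}
We claim that $\limsup_{\rho\to0}\delta(u_\rho)\leq CE$. Take a sequence
$\rho\to0$ realizing the upper limit, and points of maximal displacement in
a compact fundamental domain. Pass to a subsequence along which their
trajectories under $\gamma_1,\ldots,\gamma_J$ converge, say to
$z_0,\ldots,z_J$. If $\phi_j$ moves a point, it moves it along the flow of
$\Xi$ for time at most one, staying within $\rho$ of the band. By
\eqref{eq:band}, for each $j$, either $z_j=z_{j-1}$ or both points lie on
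one lift of an arc $S_j(x)$.

Call step $j$ \emph{active, with label $x$}, if $z_{j-1}$ lies over
$S_j(x)$. This is equivalent to $z_j$ lying over $S_j(x)$. The point does
not move at the other steps. If $j>1$ and $z_{j-1}$ lies over the initial
point $R_{j-1}(x)$, then step $j-1$ is also active with label $x$, and we
say that step $j$ \emph{continues} it. A \emph{ride} is a maximal run of
active steps, each after the first continuing the previous one. During a
ride the point stays on one lift of the concatenated path
$S_1(x),\ldots,S_J(x)$. By \eqref{eq:prefix}, it moves by at most $CE$.

Suppose that a second ride starts at step $i'$, with label $y$. Then
$z_{i'-1}$ lies over $S_{i'}^\circ(y)$. It is also the point where the
first ride ended, so it lies over $X_{i'}$. Thus $y\in Y_{i'}$, and the
second ride ends over $S_i(Y_{i'})$ at some step $i\geq i'$. A third ride
would start at this point, over $S_j^\circ(\Lambda)$ for some $j>i$. This
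contradicts \eqref{eq:position}, and the claim follows.

\smallskip\noindent
\emph{Conclusion.}
There is a small $c_1$ with $c_1(\Lambda)\cap X_{J+1}=\emptyset$. To find
it, first move the vertices off $X_{J+1}$. Then move the remaining compact
parts of the edges, which are brushes, by perturbations slight enough to
preserve the earlier ones. For small $\rho$, the element
$u=c_1^{-1}u_\rho c_1$ lies in $G(M\setminus\Lambda)$ and satisfies
$\delta(u)\leq CE$. Write $u_\rho^{-1}R_J=c_2v$, with $c_2$ small and
$v\in G(M\setminus\Lambda)$. Then $\delta(v)\leq CE$, and
\[
 F=(FR_J^{-1}c_1)\,u\,(c_1^{-1}c_2)\,v.\qedhere
\]
\end{proof}

\section{Removal of thin factors and finite generating sets}
\label{sec:removal}

An element of $G(N)$ has eight thin factors, and we have no useful bound on
their excursions. In a long product, however, we may conjugate the letters
separately, at little cost, so that their last factors have disjoint
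supports. All these last factors together then have a norm bound which is
independent of their number. Repeating this eight times removes everything.

For a set $\calF\subseteq G$, put
\[
 s(\calF)=\liminf_{r\to\infty}\frac1r
 \inf\{\|g_1\cdots g_r\|:g_1,\ldots,g_r\in\calF\}.
\]
For a single element this is the stable norm $s(g)=\lim_r\|g^r\|/r$, which
is invariant under conjugation. Say that $\calF$ has \emph{depth $m$} if
there is $E$ such that, for every $\eta>0$, some member of $\calF$ is a
product of $m$ elements which are $(\eta,E)$-thin in $N$.

\begin{proposition}\label{prop:depth}
For every $m\geq0$ there is a constant $C_m$, depending only on $m$ and the
fixed data, with the following property. If $\calF$ has depth $m$, and
$\delta\leq\lambda$ on $\calF$ with $\lambda\geq1$, then
$s(\calF)\leq C_m\lambda$.
\end{proposition}

\begin{proof}
A set of depth zero contains the identity. Let $m\geq1$, assume the result
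for $m-1$, and let $E$ witness that $\calF$ has depth $m$. Let $C_*$ be one
more than a bound for the norms of radial elements, and put $E'=E+2C_*$. By
Lemma~\ref{lem:compare}, there is an integer $k\geq1$ such that every
$(1,E')$-thin element has norm at most $k$.

\smallskip\noindent
\emph{A block of $k$ letters.}
Let $\eta<1$ be less than the distance from $Q$ to $M\setminus N$. We
choose $k$ rows for Lemma~\ref{lem:sort} in order, taking the elements
called $g_j$ there to be trivial. In particular $P_{j,m}=1$ for all $j$.
Suppose that the rows before the $j$th have been chosen. By
Lemma~\ref{lem:sort}(1), the set
\[
 Z=K_{1,m}\cup\cdots\cup K_{j-1,m}
\]
is $\eta$-thin. Since $Q$ has dimension two, there is $c$ with
$\delta(c)<\eta$ and $c(Q)\subset N\setminus Z$. Choose a radial $\kappa$
taking $\overline N$ so close to $Q$ that $T_j=c\kappa$ satisfies
\[
 T_j(\overline N)\subset N\setminus Z.
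\]
We have $\|T_j\|\leq C_*$.

Only now do we choose $f_j\in\calF$, together with a factorization
$f_j=u_1\cdots u_m$ into elements which are $(\theta,E)$-thin in $N$. By
Lemma~\ref{lem:union}, if $\theta$ is small enough then the elements
$e_{j,b}=T_ju_bT_j^{-1}$ are $(\theta_j,E')$-thin in $N\setminus Z$. They
form the $j$th row.

Lemma~\ref{lem:sort} gives
\begin{equation}\label{eq:block}
 \prod_{j=1}^kT_jf_jT_j^{-1}=f'\,U_m,\qquad f'=U_1\cdots U_{m-1},
\end{equation}
where every $U_b$ is $(\eta,2mkE')$-thin in $N$. Moreover
$U_m=e_{1,m}\cdots e_{k,m}$, and the isotopies of these factors have
disjoint supports. Hence $U_m$ is $(1,E')$-thin, and $\|U_m\|\leq k$.

Let $\calF'$ be the set of all elements $f'$ obtained in this way, for all
admissible $\eta$. The bound $2mkE'$ does not depend on $\eta$, so $\calF'$
has depth $m-1$. By \eqref{eq:block},
\[
 \delta(f')\leq k(\lambda+2C_*)+k\leq Ck\lambda.
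\]
The induction hypothesis gives $s(\calF')\leq C_{m-1}Ck\lambda$.

\smallskip\noindent
\emph{Comparison of words.}
Take a word of length $r$ in $\calF'$. After each letter insert its element
$U_m$. By Proposition~\ref{prop:insert}, applied with a trivial letter
appended, the norm changes by at most $Crk\lambda+\Phi(Ck\lambda)$. By
\eqref{eq:block}, the result is a word of length $rk$ in $\calF$, with
elements of norm at most $2C_*$ inserted between the letters and at the
ends. Deleting these changes the norm by at most
$Crk\lambda+\Phi(C\lambda)$, by the same proposition. The terms $\Phi$ do
not depend on $r$ or on the word. Dividing by $rk$, we obtain
\[
 s(\calF)\leq s(\calF')/k+C\lambda\leq C(C_{m-1}+1)\lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:stable}]
The lower bound follows from $\delta\leq\|\cdot\|$.

Let $F\in G$ be the final map of an isotopy of excursion at most $E$, where
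$E\geq1$. Write $F=cuc'v$ as in Proposition~\ref{prop:reduce}. Applying
Proposition~\ref{prop:insert} to the word $(uv)^r$ gives
$s(F)\leq s(uv)+CE$. A radial conjugate $w$ of $uv$ lies in $G(N)$ and
satisfies $\delta(w)\leq CE$. By Proposition~\ref{prop:thin}(2), the set
$\{w\}$ has depth eight. Proposition~\ref{prop:depth} now gives
\[
 s(F)\leq CE.
\]
The element $F^n$ has an isotopy of excursion at most $n\delta(F)+E$.
Therefore $ns(F)\leq C(n\delta(F)+E)$ for all $n$, and so
$s(F)\leq C\delta(F)$. Applying this to the lifts of $f^n$ yields
\[
 n\lim_{r\to\infty}\|f^r\|/r\leq C\delta(f^n).
\]
Divide by $n$ and let $n\to\infty$.
\end{proof}

It remains to find one finite generating set. We store all the slides, step
by step, in a single homeomorphism, and read the steps in the order in
which they are stored.

\begin{proof}[Proof of Theorem~\ref{intro:main}]
We have seen that distorted elements have zero drift. Suppose that
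$\dr(f)=0$. By Theorem~\ref{intro:stable}, there are integers $n_l$ with
\[
 \|f^{n_l}\|\leq n_l/l^3,\qquad n_l\geq l^2,\qquad
 n_l\geq l(n_1+\cdots+n_{l-1}).
\]
By \eqref{eq:structure}, a lift of $f^{n_l}$ has an expression using at
most $A$ small elements and slides, with total slide length at most
$Cn_l/l^3$. Here $A$ does not depend on $l$. From now on we project
everything to $\Homeo_0(M)$.

List the small elements of all these expressions in order of $l$. By
Lemmas~\ref{lem:EK} and~\ref{lem:Fisher}, there is a finite set $S_0$ in
which those of the $l$th expression have length $O(l)$.

Cut the isotopy of each slide in the $l$th expression into steps of
displacement at most $1/l$. List all the steps, in order of $l$, as a
sequence $g_1,g_2,\ldots$, in such a way that every slide is a product
$g_{a+1}\cdots g_b$ of consecutive terms. The indices used by the $l$th
expression are at most
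\[
 b_l=\sum_{i\leq l}\bigl(Cn_i/i^2+A\bigr)=O(n_l/l).
\]
All $g_j$ are supported in $V$, and $\delta(g_j)\to0$. By \eqref{eq:equi},
the product
\[
 H=\prod_{j\geq1}T^jg_jT^{-j}
\]
converges uniformly, as does its inverse. So $H\in\Homeo_0(M)$.

For $j\geq1$, the map $T^{-j}HT^j$ preserves $V$ and agrees with $g_j$
there. Hence
\[
 \prod_{j=a+1}^bT^{-j}HT^j=T^{-a}(T^{-1}H)^{b-a}T^b
\]
agrees on $V$ with the slide $g_{a+1}\cdots g_b$, and it is a word of
length at most $3b$ in $T$ and $H$. In an expression, a slide is used only
to conjugate an element supported in $V$. So we may replace each slide by
this word without changing the value. With $S=S_0\cup\{f,T,H\}$, we get
\[
 |f^{n_l}|_S\leq A\bigl(O(l)+6b_l\bigr)=O(n_l/l).
\]
The sequence $|f^n|_S$ is subadditive, so $|f^n|_S/n\to0$.
\end{proof}

\section{Two further remarks}\label{sec:remarks}

\subsection{Non-spreading homeomorphisms}
For many four-manifolds, Theorem~\ref{intro:main} takes the form that
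Militon conjectured for surfaces.

\begin{proposition}
Suppose that $\chi(M)\ne0$, or that $M$ is the four-torus. Then an element
of $\Homeo_0(M)$ is distorted if and only if it is non-spreading.
\end{proposition}

\begin{proof}
Let $\Omega$ be the compact fundamental domain used to define $d_n$. Since
$d_n\leq2\delta(f^n)+\diam\Omega$, zero drift implies non-spreading.

Conversely, $f^n$ has a lift $g\in G$ which takes some point of $\Omega$
into $\Omega$. For the torus, this holds because all deck transformations
belong to $G$. If $\chi(M)\ne0$, every $g\in G$ has a fixed point: the
index of the fixed point class of a lift is invariant under homotopy, and
equals $\chi(M)$ for the identity \cite[Chapter I]{Ji}. As $g$ commutes
with the deck transformations, it has a fixed point in $\Omega$. In both
cases $\delta(f^n)\leq d_n+\diam\Omega$. Now apply
Theorem~\ref{intro:main}.
\end{proof}

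\begin{remark}
Some hypothesis on $M$ is needed. Let $\mathsf H$ be the real Heisenberg
group with a right-invariant metric, and let
$M=(\mathsf H/\mathsf H_\Z)\times S^1$. Let $f$ be left translation by a
noncentral element $h$. For $x,y$ in a compact set, $h^nxy^{-1}h^{-n}$
differs from $xy^{-1}$ by a central element with coordinate $O(n)$. Such an
element has length $O(\sqrt n)$, so $f$ is non-spreading. On the other
hand, any two lifts of $f^n$ in $G$ differ by a central deck
transformation. They all induce translation by $n$ times the image of $h$
on the quotient $\R^2$ of $\mathsf H$ by its center. Thus $\dr(f)>0$, and
$f$ is undistorted.
\end{remark}

\subsection{Twists along distorted loops}
Let $O$ be a tubular neighborhood of a smooth embedded circle representing
$a\in\pi_1(M)$. A \emph{twist along $a$} is the final map of an isotopy,
compactly supported in $O$, which turns the circle once around. Maps of
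this kind are used in \cite[Section 3]{MR}, where they are shown to be
undistorted if $a$ is undistorted. The converse now follows.

\begin{proposition}
A twist along $a$ is distorted in $\Homeo_0(M)$ if and only if $a$ is
distorted in $\pi_1(M)$. In that case every element of $G(O)$ is distorted
in $\Homeo_0(M)$.
\end{proposition}

\begin{proof}
Write $|\cdot|$ for a word length on $\pi_1(M)$. If $f\in G(O)$, then $f^n$
moves points by $O(n)$ along the universal cover of $O$. Hence there is a
constant $L$ with
\[
 \delta(f^n)\leq L+L\max_{|j|\leq Ln}|a^j|.
\]
If $a$ is distorted, the right side is $o(n)$, and
Theorem~\ref{intro:main} applies. If $f$ is a twist, a lift of $f^n$ fixes
one point and translates another by $a^n$, where the two points do not
depend on $n$. So if $a$ is undistorted, then $d_n$ grows linearly and
$\dr(f)>0$.
\end{proof}

Every finitely presented group is the fundamental group of a closed smooth
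four-manifold. For $\langle a,t\mid tat^{-1}=a^3\rangle$ we have
$|a^j|=O(\log(|j|+2))$, which gives the example of the introduction.

\end{document}
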